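\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{quest}[theor]{Question}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\JJ}{\mathbb J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

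\begin{document}
\title[Finiteness of totally geodesic hypersurfaces]{On the finiteness of totally geodesic hypersurfaces in K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact Shimura variety uniformized by a ball or a Lie ball often contains infinitely many closed totally geodesic complex hypersurfaces. We show that this property characterizes such varieties within two large classes of K\"ahler manifolds, with no homogeneity assumed.

Let $X$ be a smooth projective variety with ample canonical bundle, endowed with its K\"ahler--Einstein metric. We prove that if $X$ contains closed totally geodesic hypersurfaces of unbounded volume, then a finite \'etale cover of $X$ has an arithmetic quotient of a ball or of a Lie ball as a direct factor.

We also prove that a compact real-analytic K\"ahler manifold of negative holomorphic bisectional curvature containing infinitely many closed totally geodesic complex hypersurfaces is, up to scaling, isometric to an arithmetic ball quotient. This is the complex counterpart of a theorem of Filip, Fisher and Lowe.
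\end{abstract}

\maketitle

\section{Introduction}

\subsection{Totally geodesic hypersurfaces}

Let $(X,g)$ be a compact connected K\"ahler manifold of dimension $n\geq 2$. A \emph{closed totally geodesic hypersurface} of $X$ is the image of a holomorphic, totally geodesic immersion of a compact connected complex manifold of dimension $n-1$. This paper asks when there can be infinitely many of them.

\subsubsection{The locally symmetric motivation}
Let $D$ be the ball, which is the symmetric domain of $\mathrm{SU}(n,1)$, or the Lie ball, which is that of $\mathrm{SO}(n,2)$. For $n=2$ the Lie ball is the bidisc. Both domains contain totally geodesic hypersurfaces. Suppose that $X=\Gamma\backslash D$ with $\Gamma$ arithmetic, and that one of these hypersurfaces has closed image in $X$. Its Hecke translates are again closed and totally geodesic, so that:

\medskip
\begin{tabular}{l|p{11.5cm}}
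$(\star)$ & $X$ contains infinitely many closed totally geodesic hypersurfaces, and their volumes are unbounded.
\end{tabular}

\medskip\noindent
These are the special divisors of unitary and orthogonal Shimura varieties.

\subsubsection{Arithmeticity}
Conversely, an abundance of totally geodesic submanifolds forces a lattice to be arithmetic. For real hyperbolic manifolds this was shown by Margulis and Mohammadi \cite{MM} in dimension three and by Bader, Fisher, Miller and Stover \cite{BFMS1} in general. For the ball it was obtained independently in \cite{BFMS2} and \cite{BU}. We state the case of hypersurfaces.

\begin{theor}[Bader--Fisher--Miller--Stover, Baldi--Ullmo] \label{arith}
A compact ball quotient of dimension at least two containing infinitely many closed totally geodesic hypersurfaces is arithmetic.
\end{theor}

\subsection{Beyond locally symmetric spaces}

Theorem \ref{arith} takes local symmetry as a hypothesis. The problem we consider is to obtain it as a conclusion.

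\subsubsection{The Riemannian case}
The model for such a statement is the main result of \cite{FFL}.

\begin{theor}[Filip--Fisher--Lowe] \label{FFL}
A closed real-analytic Riemannian manifold of dimension at least three and negative sectional curvature, which contains infinitely many closed totally geodesic real hypersurfaces, is up to scaling an arithmetic hyperbolic manifold.
\end{theor}

Filip, Fisher and Lowe also raise the problem of higher codimension, where the other symmetric spaces of rank one must appear.

\subsubsection{The K\"ahler case}
Complex hypersurfaces have real codimension two, so they are the first instance of that problem. K\"ahler geometry also suggests a version with no assumption on the sectional curvature. If $K_X$ is ample, then by the theorem of Aubin and Yau $X$ has a unique K\"ahler metric with $\Ric=-g$, and this metric is real-analytic. Its totally geodesic subvarieties depend only on the algebraic variety $X$. When $X$ is a Shimura variety they are the weakly special subvarieties.

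\begin{quest} \label{question}
Suppose that $g$ is either
\begin{enumerate}
\item[(a)] the K\"ahler--Einstein metric of a variety with ample canonical bundle, or
\item[(b)] a real-analytic K\"ahler metric of negative curvature.
\end{enumerate}
Is $(\star)$ always accounted for by a Shimura variety?
\end{quest}

We know of no earlier answer, even for surfaces, when $g$ is not assumed locally symmetric.

\begin{rem}
The proofs of Theorem \ref{arith} use homogeneous dynamics or variations of Hodge structure, and both start from the embedding of $\pi_1(X)$ in a Lie group. In case (a) the variety $X$ may be simply connected, and its geodesic flow need not have the hyperbolicity on which Theorem \ref{FFL} relies.
\end{rem}

\subsection{Main results}

We answer both parts of Question \ref{question} positively.

\begin{theor} \label{main}
Let $(X,g)$ be a compact connected K\"ahler manifold of dimension $n\geq2$.
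\begin{itemize}
\item[(a)] Suppose that $\Ric=-g$ and that $X$ contains closed totally geodesic hypersurfaces of unbounded volume. Then a finite \'etale cover of $X$ is a K\"ahler product $S\times X'$, where $S$ is an arithmetic quotient of a ball or of a Lie ball, of dimension at least two.
\item[(b)] Suppose that $g$ is real-analytic with negative holomorphic bisectional curvature, and that $X$ contains infinitely many closed totally geodesic hypersurfaces. Then $g$ has constant holomorphic sectional curvature, and $X$ is an arithmetic ball quotient.
\end{itemize}
\end{theor}

Negative sectional curvature implies the curvature hypothesis of (b). The condition on volumes in (a) cannot be dropped, as the slices of a product with a curve show. To isolate this phenomenon we borrow a word from the theory of Shimura varieties \cite{Ullmo}.

\begin{defi}
A closed totally geodesic hypersurface, with normalization $Y\to X$, is a \emph{factor} if this map is the restriction to a slice of a dominant morphism $Y\times T\to X$, where $T$ is an irreducible curve.
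\end{defi}

We obtain a finiteness statement, which applies for instance to all simply connected varieties with ample canonical bundle.

\begin{cor} \label{cor1}
Suppose that $\Ric=-g$ and that no finite \'etale cover of $X$ splits as in Theorem \ref{main}(a). Then all but finitely many closed totally geodesic hypersurfaces of $X$ are factors.
\end{cor}

A positivity assumption removes the factors altogether.

\begin{cor} \label{cor2}
Let $X$ be a smooth projective variety of dimension at least two with ample cotangent bundle. Unless $X$ is an arithmetic ball quotient, its K\"ahler--Einstein metric has only finitely many closed totally geodesic hypersurfaces.
\end{cor}

\section{Closed versus local hypersurfaces, Jacobi fields versus Killing fields}

In this section $g$ is any real-analytic K\"ahler metric on $X$. We place an infinite set of closed totally geodesic hypersurfaces inside a continuous family of local ones, and we describe the structure that this family induces on each closed member.

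We write $\langle\,,\rangle$ for the Hermitian metric, linear in the first variable, so that $g=\Re\langle\,,\rangle$ and $\omega=-\Im\langle\,,\rangle$. The bisectional curvature of two unit vectors $a,b$ is $R(a,\bar a,b,\bar b)$. We use freely Nomizu's theorem \cite{Nomizu} that a local Killing field on a simply connected analytic Riemannian manifold extends globally.

\medskip
Let $\pi:P\to X$ be the bundle of complex hyperplanes in $TX$. Let $\cD\subset TP$ be the analytic distribution whose value at a hyperplane $H$ is the horizontal lift of $H$ for the Levi-Civita connection. Its integral manifolds of real dimension $2(n-1)$ are exactly the Gauss lifts of local totally geodesic complex hypersurfaces. We identify a closed totally geodesic hypersurface with its lift $Y\subset P$, which is a compact submanifold. Then $\pi|_Y$ is an immersion, and there is a parallel holomorphic splitting
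\begin{equation} \label{split}
\pi^*TX|_Y=TY\oplus N.
\end{equation}

The idea of taking an analytic closure in the bundle of hyperplanes comes from \cite{FFL}.

\begin{prop} \label{closure}
Any infinite set of closed totally geodesic hypersurfaces contains a sequence $(Y_i)$ of distinct elements with the following property. There is a locally closed analytic submanifold $A\subset P$, semianalytic in $P$ and of pure real dimension $2(n-1)+d$ with $1\leq d\leq 2n$, such that:
\begin{enumerate}
\item $\cD$ is tangent to $A$ and integrable on $A$, and every $Y_i$ is a leaf of $A$;
\item an analytic function on $P$ which vanishes on infinitely many $Y_i$ vanishes on $A$;
\item the differentials of such functions span the conormal bundle of $A$.
\end{enumerate}
\end{prop}

\begin{proof}
The ring of real-analytic functions on $P$ is noetherian \cite{Frisch}, and analytic vector bundles on $P$ are generated by their global analytic sections \cite{Grauert}. Choose a countably infinite subset $\{Y_i\}$ whose ideal $I$ is maximal among the ideals of infinite subsets. A function vanishing on infinitely many $Y_i$ then lies in $I$. Let $c$ be the maximal rank of $dI$ on the zero set $V(I)$, and let $A\subset V(I)$ be the semianalytic locus where this rank is attained.

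We check that $A$ is smooth by Whitney's argument \cite{Whitney}. Given $p\in A$, choose $f_1,\dots,f_c\in I$ and analytic vector fields $\eta_1,\dots,\eta_c$ such that $\delta=\det(\eta_jf_k)$ is non-zero at $p$. For any analytic vector field $\eta$, Cramer's rule gives a field $\eta'=\delta\eta-\sum a_j\eta_j$ killing all the $f_k$. By maximality of $c$, the derivation $\delta\eta'$ preserves $I$. Near $p$ these derivations span the tangent bundle of the manifold $\{f_1=\dots=f_c=0\}$. Hence every element of $I$ vanishes on this manifold to infinite order at $p$, and $A$ coincides with it near $p$. This proves (2) and (3).

A global analytic section of $\cD$ is tangent to every $Y_i$, so it preserves $I$. Its flow therefore preserves $V(I)$ and the rank of $dI$. Thus $\cD$ is tangent to $A$, and any $Y_i$ which meets $A$ is contained in $A$. Since $\delta\notin I$, all but finitely many $Y_i$ meet $A$, and we discard the others. The Frobenius tensor of $\cD$ vanishes on the $Y_i$, hence on $A$. Finally $A$ has finitely many connected components, so $d\geq 1$.
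\end{proof}

The case $d=1$ is settled by a homological argument of a kind familiar for foliations of codimension one, see \cite{Haefliger}.

\begin{lem} \label{codim1}
If $d=1$, the volumes of the $Y_i$ are bounded.
\end{lem}

\begin{proof}
Let $M$ be the orientation cover of $A$. Its rational homology is finite dimensional, because $A$ is semianalytic in a compact manifold. Replace each $Y_i$ by a component of its preimage. We get disjoint compact oriented real hypersurfaces of $M$. Choose $b$ such that $[Y_1],\dots,[Y_b]$ span all their classes.

Let $i>b$. A relation expressing $[Y_i]$ in terms of $[Y_1],\dots,[Y_b]$ is the boundary of a chain. This chain is a locally constant function $\varphi$ on the complement of these $b+1$ hypersurfaces, with relatively compact support, which jumps across $Y_i$. Choose $t\neq0$ strictly between the values of $\varphi$ on the two sides of $Y_i$. One of the sets $\{\varphi>t\}$, $\{\varphi<t\}$ is relatively compact, and its boundary gives
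$$[Y_i]=\sum_{j\leq b}\varepsilon_j[Y_j],\qquad \varepsilon_j\in\{0,\pm1\}.$$
It remains to integrate the closed form $\pi^*\omega^{n-1}$.
\end{proof}

Now let $Y$ be one of the $Y_i$, with universal cover $\tY$ and fundamental group $\Gamma$. Let $G\supset\Gamma$ be the Lie group of holomorphic isometries of $\tY$, and $\fg$ its Lie algebra. Let $\cP$ be the space of \emph{Killing potentials}, that is, of real functions on $\tY$ whose Hamiltonian field lies in $\fg$. Thus $\cP/\RR\simeq\fg$.

The normal bundle of the leaf $Y$ in $A$ is flat. Its flat sections over $\tY$ form a real representation $\JJ$ of $\Gamma$ of dimension $d$, the linear holonomy. Through $d\pi$, an element of $\JJ$ gives a section $s$ of $N$ over $\tY$. This section is holomorphic because the leaves are complex. It is a Jacobi field along each geodesic of $\tY$ because the leaves are totally geodesic. The corresponding variation of the Gauss lift at $y$ has horizontal part $s(y)$ and vertical part $\nabla s(y)$. Hence for every $y\in\tY$,
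\begin{equation} \label{inj}
s\longmapsto (s(y),\nabla s(y))\quad\text{is injective on }\JJ,
\end{equation}
and we regard $\JJ$ as a real subspace of $H^0(\tY,N)$.

For sections $s,s'$ of $N$, put $\mu_{s,s'}=\omega(s,s')$. If $s,s'$ are holomorphic and linearly independent over $\RR$, then
\begin{equation} \label{mu}
\mu_{s,s'}=|s|^2\,\Im(s'/s)\not\equiv0.
\end{equation}
In particular $\pi(A)$ has non-empty interior when $d\geq2$.

It is classical that the leaves of a totally geodesic foliation are locally isometric to each other \cite{BH}. We need the following K\"ahler form of this fact.

\begin{prop} \label{chart}
Near any point of $Y$ there is an analytic foliation chart $U\times\Lambda$ of $A$, where $U\subset\tY$ is a ball and $\Lambda$ is a neighbourhood of $0\in\RR^d$, with the following properties. Let $F:U\times\Lambda\to X$ be the projection, and let $\partial F/\partial\lambda_j=dF(\xi_j)+s_j$ be the decomposition into tangential and normal parts. Then for every $\lambda\in\Lambda$:
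\begin{enumerate}
\item $F(\cdot,\lambda)$ is a holomorphic isometric immersion of $U$;
\item $\xi_j(\cdot,\lambda)\in\fg$;
\item $\mu_{s_j,s_k}(\cdot,\lambda)\in\cP$, with Hamiltonian field $\pm[\partial_{\lambda_j}-\xi_j,\,\partial_{\lambda_k}-\xi_k]$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with any analytic foliation chart. A vector field $v$ on $\Lambda$ has a unique lift $\tilde v$ whose image under $dF$ is normal to the hypersurfaces. The flow of $\tilde v$ preserves the metrics of the plaques, since their second fundamental forms vanish. It also preserves their K\"ahler forms, since $\iota_{\tilde v}F^*\omega$ vanishes on the plaques. Transport along the rays of $\Lambda$ therefore gives a chart satisfying (1). In this chart the flows of both $\partial_{\lambda_j}$ and $\partial_{\lambda_j}-\xi_j$ preserve the K\"ahler structures of the plaques, whence (2). For (3), evaluate $dF^*\omega=0$ on $\partial_{\lambda_j}-\xi_j$, $\partial_{\lambda_k}-\xi_k$ and a vector field on $U$.
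\end{proof}

Pairs of Jacobi fields thus produce Killing fields on $\tY$. Killing fields on a universal cover are in turn controlled by the following theorem \cite{Nadel}, \cite{Frankel}.

\begin{theor}[Nadel, Frankel] \label{NF}
A compact complex manifold with ample canonical bundle has a finite \'etale cover biholomorphic to $X_1\times X_2$, where $X_1$ is a quotient of a bounded symmetric domain and the universal cover of $X_2$ has discrete automorphism group.
\end{theor}

The difficulty in Theorem \ref{main}(a) is to pass from the hypersurfaces to $X$ itself. It will follow from Theorem \ref{NF} and the next statement.

\begin{theor} \label{killing}
If $\Ric=-g$ and $X$ contains closed totally geodesic hypersurfaces of unbounded volume, then the universal cover $\tX$ carries a non-zero Killing field.
\end{theor}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{killing}}

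Suppose that $\tX$ has no non-zero Killing field, so that $X$ has none locally. A \emph{scalar invariant} of a Riemannian metric is a complete contraction of a tensor product of covariant derivatives of its curvature. By a theorem of Console and Olmos \cite{CO}, on a dense open set the common kernel of the differentials of the scalar invariants is spanned by local Killing fields. Hence there are scalar invariants $f_1,\dots,f_{2n}$ whose Jacobian $\Delta$ is a non-zero analytic function on $X$.

Apply Proposition \ref{closure} to a sequence of hypersurfaces whose volumes tend to infinity. Lemma \ref{codim1} gives $d\geq2$, so $\Delta\circ\pi$ does not vanish identically on $A$. We fix a leaf $Y=Y_i$ on which it does not vanish identically. We take a chart as in Proposition \ref{chart} and restrict it to the first two coordinates, so that from now on $\Lambda\subset\RR^2$. Then
\begin{equation} \label{metric}
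F^*g=\Big|dy+\sum_j\xi_j\,d\lambda_j\Big|_{g_Y}^2+\sum_{j,k}q_{jk}\,d\lambda_j\,d\lambda_k,
\qquad q_{jk}=\Re\langle s_j,s_k\rangle .
\end{equation}
Put $\mu=\mu_{s_1,s_2}$. We have $\det(q_{jk})=\mu^2$, and $F$ is a local diffeomorphism wherever $\mu\neq0$.

\medskip
\noindent\emph{Step 1: the coefficients of \eqref{metric} lie in a finite dimensional representation of $G$.}

By \eqref{split} and the Einstein equation, the curvature form of $N$ is $-\omega_Y-\rho_Y$, where $\rho_Y$ is the Ricci form of $Y$. It is therefore determined by the K\"ahler metric of $Y$, and the same holds for every plaque. This has two consequences.
\begin{itemize}
\item Every element of $G$ lifts to an automorphism of the Hermitian holomorphic line bundle $N$ over $\tY$.
\item For every $\lambda$, the normal bundle of $F(\cdot,\lambda)$ is isomorphic to $N|_U$ as a Hermitian holomorphic line bundle.
\end{itemize}
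The lifts and the isomorphisms are unique up to constants of modulus one. We may thus view $s_j(\cdot,\lambda)$ as an element of $H^0(U,N)$.

On a connected open set, the map $a\otimes\bar b\mapsto\langle a,b\rangle$ is injective on $H^0(N)\otimes\overline{H^0(N)}$. Say that a real function $\varphi$ has \emph{finite rank} if it lies in the image. In that case let $\supp\varphi$ be the smallest subspace $W\subset H^0(N)$ such that $\varphi$ comes from $W\otimes\overline W$.

The elements of $\cP$ which have finite rank on $\tY$ form a finite dimensional $G$-stable space. The sum $W$ of their supports is therefore finite dimensional, and is stable under the lifts of elements of $G$. Let $\cH$ be the real span of the functions $\Re\langle a,b\rangle$ with $a,b\in W$. It is a finite dimensional representation of $G$.

For each $\lambda$ the function $\mu(\cdot,\lambda)$ belongs to $\cP$ and has finite rank on $U$. Its support is the complex span of $s_1(\cdot,\lambda)$ and $s_2(\cdot,\lambda)$, since these sections are independent over $\RR$. By Lemma \ref{continuation} below, both sections extend to elements of $W$. Hence $q_{jk}(\cdot,\lambda)\in\cH$, and the tensor \eqref{metric} is encoded by an analytic map
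$$m=(\xi_1,\xi_2,q_{11},q_{12},q_{22}):\Lambda\longrightarrow E:=\fg^{\oplus2}\oplus\cH^{\oplus 3}.$$

\medskip
\noindent\emph{Step 2: no non-zero $\xi\in\fg$ has only real eigenvalues on $E$.}

We play algebraicity against recurrence, as in Dani's proof of the Borel density theorem \cite{Dani} and in Gromov's theory of rigid structures \cite{Gromov}.

Let $f$ be a scalar invariant involving at most $k$ derivatives of the metric. Let $E_k$ be the space of $k$-jets at $0$ of maps $\Lambda\to E$. As a representation of $G$ it is a sum of copies of $E$. Any map $\Lambda\to E$ defines a symmetric tensor on $\tY\times\Lambda$ by the formula \eqref{metric}. Where this tensor is non-degenerate, the value of its invariant $f$ at $(y,0)$ is a rational function $\Phi_y$ of the jet, with denominator a power of $\det(q_{jk})(y,0)$. By naturality,
$$\Phi_{\gamma y}(u)=\Phi_y(\gamma^{-1}u)\qquad(\gamma\in G,\ u\in E_k).$$

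Let $u$ be the jet of $m$, and let $\mu_0=\mu(\cdot,0)\in\cP$. We also write $f$ for the pull-back to $\tY$ of the invariant of $X$. The equality $f(y)=\Phi_y(u)$ holds for $y\in U$ with $\mu_0(y)\neq0$. By analytic continuation it holds for all $y\in\tY$ with $\mu_0(y)\ne0$.

Suppose that $\xi$ has only real eigenvalues on $E$, and fix $y$ with $\mu_0(y)\neq0$. For $\gamma\in G$ close to $1$, the bounded function
$$\psi_\gamma(t)=f(\gamma\exp(t\xi)\,y)=\Phi_y\big(\exp(-t\xi)\gamma^{-1}u\big)$$
is a quotient of two linear combinations of functions $t^le^{at}$ with $a$ real. It therefore has a limit as $t\to+\infty$.

On the other hand $G$ acts properly on $\tY$ and $Y$ is compact, so $\Gamma$ is a cocompact lattice in $G$. Right translation by $\exp(t\xi)$ preserves the finite Haar measure of $\Gamma\backslash G$, and $\psi_\gamma$ depends only on $\Gamma\gamma$. By Poincar\'e recurrence, for almost every $\gamma$ there are $t_l\to+\infty$ such that $\psi_\gamma(t+t_l)\to\psi_\gamma(t)$ for all $t$. Hence $\psi_\gamma$ is constant for almost every $\gamma$ near $1$, and by continuity so is $\psi_1$.

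Thus $\xi$ annihilates $f_1,\dots,f_{2n}$. It vanishes on the dense open subset of $\tY$ where $\Delta\neq0$, so $\xi=0$.

\medskip
\noindent\emph{Step 3: $\fg=0$.}

Let $\mathfrak r$ be the radical of $\fg$. The ideal $[\fg,\mathfrak r]$ acts nilpotently in every finite dimensional representation, so it is zero by Step 2. For the same reason $\fg$ has no non-compact simple factor. Hence $\fg=\mathfrak k\oplus\mathfrak a$, where $\mathfrak k$ is compact semisimple and $\mathfrak a$ is the centre.

The group $G$ permutes the finitely many weights of $\mathfrak a$ on $E\otimes\CC$. By Step 2 their imaginary parts span $\mathfrak a^*$, so $G$ acts on $\mathfrak a$ through a finite group. It also preserves the Killing form of $\mathfrak k$. Therefore $\fg\otimes\CC$ defines a unitary flat bundle on $Y$. Evaluation of vector fields is a holomorphic map from this bundle to $TY$. By Lemma \ref{general type} below this map is zero, and so $\fg=0$.

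\medskip
\noindent\emph{Step 4: conclusion.}

Now $\xi_j=0$ and $\cP=\RR$. Thus $F^*g=g_Y+q$, where $q=q_y$ is a family of metrics on $\Lambda$, and each $\mu(\cdot,\lambda)$ is a non-zero constant. For every $\lambda$, the sections $s_1(\cdot,\lambda)$ and $s_2(\cdot,\lambda)$ span $W=\supp(1)$ over $\CC$.

If $\dim W=1$, then $\cH=\RR$ and $q$ does not depend on $y$. So $X$ is locally a Riemannian product with a surface factor. This factor is Einstein, hence has constant curvature and carries Killing fields, a contradiction.

If $\dim W=2$, put $a_j=s_j(\cdot,0)$ and write $(s_1,s_2)=(a_1,a_2)M$ with $M=M(\lambda)\in\mathrm{GL}_2(\CC)$. Let $\epsilon$ be the standard alternating $2\times 2$ matrix. Since $\mu(\cdot,\lambda)$ is a multiple of $\mu_0$, the matrix $M\epsilon\overline M{}^{t}$ is a multiple of $\epsilon$. So is $M\epsilon M^t$. Hence $\overline M$ is proportional to $M$, and $M$ is a real matrix up to a scalar of modulus one. There is therefore a frame $e_1,e_2$ of $T\Lambda$ such that
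$$q_y(e_j,e_k)=\Re\langle a_j,a_k\rangle(y)$$
does not depend on $\lambda$. These functions of $y$ are not all constant, as $|a_1|^2$ and $|a_2|^2$ are not proportional. Choose $y$ and $w\in T_yU$ with $\dot q:=\partial_wq\neq0$.

The tensor $\dot q$ on $(\Lambda,q_y)$ is trace free, because $\det q=\mu^2$ does not depend on $y$. By the Codazzi equation, the restriction of $\Ric(w,\cdot)$ to $T\Lambda$ equals $\frac12(\operatorname{div}\dot q-d\operatorname{tr}\dot q)$, and it vanishes since $g$ is Einstein. So $\dot q$ is the real part of a holomorphic quadratic differential on $(\Lambda,q_y)$. Its norm is a non-zero constant, as $q_y$ and $\dot q$ have constant coefficients in the frame $(e_j)$.

In a coordinate $z$ for which this differential is $dz^2$, the metric $q_y$ is thus a constant multiple of $|dz|^2$. The fields $e_j$ have constant lengths and make constant angles with the eigendirections of $\dot q$, so they have constant coefficients in this coordinate. They therefore commute, and are Killing fields of $g_Y+q$. This contradiction proves Theorem \ref{killing}, given the two lemmas which follow. \qed

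\medskip
The first is a continuation principle which goes back to Calabi \cite{Calabi}.

\begin{lem} \label{continuation}
Let $\varphi$ be a real-analytic function on $\tY$ which has finite rank on $U$. Then the elements of its support extend holomorphically to $\tY$, and $\varphi$ has finite rank on $\tY$.
\end{lem}

\begin{proof}
Consider the connected open sets $V$ on which $N$ has a holomorphic frame $e$ and $\varphi/|e|^2=h(z,\bar z)$, with $h$ holomorphic on $V\times\overline V$. They form a basis of the topology. Let $W_V$ be the span of the sections $h(\cdot,\bar w)e$ for $w\in V$. It does not depend on $e$. It is finite dimensional if and only if $\varphi$ has finite rank on $V$, and then it is the support of $\varphi|_V$.

Let $V'\subset V$, with $W_{V'}$ finite dimensional. The condition $h(\cdot,\bar w)e|_{V'}\in W_{V'}$ holds for $w\in V'$, hence for all $w\in V$ by the identity theorem. So restriction is an isomorphism $W_V\to W_{V'}$. The spaces $W_V$ thus form a local system of finite rank on $\tY$, and this local system is trivial.
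\end{proof}

\begin{lem} \label{general type}
Suppose that $K_X$ is ample, and let $Y$ be one of the leaves $Y_i$ of Proposition \ref{closure}. Then $K_Y$ is big, and every holomorphic map from a unitary flat bundle to $TY$ is zero.
\end{lem}

\begin{proof}
The variety $Y$ is projective and $K_Y=K_X|_Y+N$, with $K_X|_Y$ ample. The complex span of $\JJ$ in $H^0(\tY,N)$ has some dimension $r\geq1$. It defines a flat bundle $\cV$ on $Y$ with a non-zero map to $N$. A rational curve through a general point of $Y$ lifts to $\tY$, so $N$ has non-negative degree on it, and $K_Y$ has positive degree. Hence $Y$ is not uniruled, and $K_Y$ is pseudo-effective by \cite{BDPP}.

For $l$ large, taking the jets of flat sections embeds $\cV$ in the bundle of $l$-jets of $N$. That bundle is filtered with graded pieces $\mathrm{Sym}^j\Omega^1_Y\otimes N$. Taking the determinants of the induced graded pieces of $\cV$ gives a non-zero map
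$$\det\cV\otimes N^{-r}\longrightarrow(\Omega^1_Y)^{\otimes t}$$
for some $t\geq 0$. As $K_Y$ is pseudo-effective, a theorem of Campana and P\u aun \cite{CP} says that every torsion free quotient of $(\Omega_Y^1)^{\otimes t}$ has pseudo-effective determinant. Since $\det\cV$ is numerically trivial, $cK_Y+rN$ is pseudo-effective for some $c\geq0$. Therefore $(c+r)K_Y=rK_X|_Y+(cK_Y+rN)$ is big.

Let $\cF\subset TY$ be the saturation of the image of a unitary flat bundle, and suppose that it has rank $e\geq1$. Then $\det\cF$ receives a non-zero map from a unitary flat bundle, so it is pseudo-effective. Contraction embeds the big line bundle $K_Y\otimes\det\cF$ in $\Omega_Y^{n-1-e}$. This contradicts Bogomolov's theorem \cite{Bogomolov} that an invertible subsheaf of $\Omega^p_Y$ has Iitaka dimension at most $p$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(a)}

The hypothesis is inherited by finite \'etale covers. By Theorem \ref{NF} we may assume that
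$$X=S_1\times\dots\times S_l\times X_2,$$
where each $S_j$ is the quotient of a bounded symmetric domain by an irreducible lattice, and $\tX_2$ has discrete automorphism group. By uniqueness, $g$ is the product of the K\"ahler--Einstein metrics.

Let $\tX=\prod_\alpha M_\alpha$ be the de Rham decomposition. We may assume that $\pi_1(X)$ preserves each factor. No $M_\alpha$ is Ricci-flat, so each has only the two parallel complex structures $\pm J$. It follows that Killing fields are holomorphic. In particular $\tX_2$ has no non-zero Killing field, and so no de Rham factor of dimension one.

Let $Y$ be a closed totally geodesic hypersurface. Since $N$ is parallel, the set $\Sigma$ of those $\alpha$ for which $N$ projects non-trivially to $TM_\alpha$ is the same at all points of $Y$. For $\alpha\in\Sigma$, the image of $N$ is a parallel line subbundle of the pull-back of $TM_\alpha$ to $\tY$.

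Suppose that $|\Sigma|\geq2$. For $\alpha\in\Sigma$ the projection $\tY\to M_\alpha$ is then a submersion. A local section of it yields a parallel line bundle in $TM_\alpha$ over an open set. Since $M_\alpha$ is analytic and irreducible, it has dimension one and is a disc. Moreover $N$ is isomorphic, with its connection, to the pull-back of $TM_\alpha$. So the K\"ahler forms of the $M_\alpha$, $\alpha\in\Sigma$, all have the same pull-back to $\tY$. This excludes $|\Sigma|\geq3$, for then $\tY$ would map submersively to the product of two of these discs.

Thus $M_\Sigma=\prod_{\alpha\in\Sigma}M_\alpha$ is either irreducible or a bidisc. We may assume that our hypersurfaces of unbounded volume all have the same $\Sigma$. If $\Sigma$ involved a factor of $\tX_2$, they would be pulled back from $X_2$, contradicting Theorem \ref{killing} for $X_2$. So $M_\Sigma$ is symmetric.

Suppose that $\Sigma$ contains some but not all of the factors of $\widetilde S_j$. The remaining factors define a foliation of $S_j$ with dense leaves, by irreducibility of the lattice. The closed set $\pi(Y)$ is saturated for this foliation, so it is a union of slices $S_j\times\{\mathrm{pt}\}$. This contradicts the definition of $\Sigma$.

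We conclude that $X=S\times X'$, where $S$ has universal cover $M_\Sigma$ and is either one of the $S_j$ or a product of two curves. Our hypersurfaces are pulled back from $S$, and $\dim S\geq2$ since their volumes are unbounded.

By Onishchik's classification of symmetric spaces of index at most two (see \cite{BO}), an irreducible bounded symmetric domain with a totally geodesic submanifold of real codimension two is a ball or a Lie ball. It remains to prove that $S$ is arithmetic. For the ball this is Theorem \ref{arith}. For an irreducible quotient of a Lie ball it is Margulis' arithmeticity theorem in higher rank. If $S$ is a product of two curves, our hypersurfaces are infinitely many \'etale correspondences between them. The two Fuchsian groups are then commensurable up to conjugation and have infinite index in their commensurators, so they are arithmetic by Margulis' commensurator criterion \cite[Ch.~IX]{Margulis}. \qed

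\subsection{Proof of Theorem \ref{main}(b) when $d\neq2$} \label{dbig}

Let $(Y_i)$, $A$ and $d$ be given by Proposition \ref{closure}, and let $Y$ be any of the $Y_i$. The curvature hypothesis makes $N$ negative and $\Omega^1_Y$ ample. In particular $N$ receives no non-zero map from a flat line bundle, so $d\geq2$.

It suffices to prove that $d=2n$. Indeed, every hyperplane $H\in A$, with unit normal $\nu$, satisfies
\begin{equation} \label{codazzi}
R(a,\bar c,b,\bar\nu)=0\qquad(a,b,c\in H).
\end{equation}
If $d=2n$, then $A$ is open in $P$, and \eqref{codazzi} holds on all of $P$ by analyticity. Taking $a=b=c$ shows that the holomorphic sectional curvature has zero differential on each $\mathbb P(T_xX)$. It is then constant by Schur's lemma, and Theorem \ref{arith} gives the arithmeticity.

\medskip
We first observe the following:
\begin{equation} \label{dichotomy}
\parbox{12cm}{If $\mu_{s,s'}$ is non-constant for some $s,s'\in\JJ$, then $\tY$ is a ball with an invariant metric, and $\mu:\bigwedge^2\JJ\to\cP/\RR\simeq\mathfrak{su}(n-1,1)$ is surjective.}
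\end{equation}
In this case $\fg\neq0$ by Proposition \ref{chart}. Apply Theorem \ref{NF} to $Y$. Neither a non-trivial product nor a compact quotient of a domain of rank at least two has ample cotangent bundle \cite{Mok}. So $\tY$ is biholomorphic to a ball. The image of $\bigwedge^2\JJ$ in $\fg\subset\mathfrak{su}(n-1,1)$ is non-zero and $\Gamma$-stable. By the Borel density theorem it is all of $\mathfrak{su}(n-1,1)$, which proves \eqref{dichotomy}.

Assume now that $d\geq3$. Any alternating form on $\JJ$ vanishes on some independent pair. By \eqref{mu} the functions $\mu_{s,s'}$ cannot all be constant, so \eqref{dichotomy} applies. For $y\in\tY$, let $\JJ_y\subset\JJ$ be the subspace of sections vanishing at $y$.

\medskip
\noindent\emph{The case $n\geq3$.}
Take $y$ in the dense open set where $\JJ\to N_y$ is surjective, and write $\JJ=\JJ_y\oplus\RR s_1\oplus\RR s_2$. A unit normal $\nu$ identifies $N_y$ with $\CC$. By \eqref{dichotomy} the differentials $d\mu_{s,s'}(y)$ span the real cotangent space of $Y$. They lie in the real span of $d\mu_{s_1,s_2}(y)$ and of the real and imaginary parts of the complex linear forms $\ell=\nabla s(y)$, $s\in\JJ_y$. By parity of dimensions, these forms $\ell$ span $T_y^*Y$ over $\CC$.

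Each such $\ell$ is a tangent vector at $H=T_yY$ to the fibre of $A\to X$. Write $\ell=\langle\cdot,w\rangle$ and differentiate \eqref{codazzi} in this direction. This replaces each $a\in H$ by $a+t\ell(a)\nu$, and $\nu$ by $\nu-tw$. On $H$ we have
$$R(a,\bar c,b,\bar w)=-\kappa\big(\langle a,c\rangle\langle b,w\rangle+\langle b,c\rangle\langle a,w\rangle\big)$$
for a constant $\kappa>0$. Setting $\beta(a,\bar c)=R(a,\bar c,\nu,\bar\nu)+\kappa\langle a,c\rangle$, we find
$$\beta(a,\bar c)\,\ell(b)+\beta(b,\bar c)\,\ell(a)+R(a,\bar\nu,b,\bar\nu)\,\overline{\ell(c)}=0.$$
If $\ell\neq0$ and $c\in\ker\ell$, this gives $\beta(\cdot,\bar c)=0$. As $n\geq 3$ there are two independent forms $\ell$, and their kernels span $H$. So $\beta=0$, and then $R(a,\bar\nu,b,\bar\nu)=0$. By continuity both identities hold everywhere on $\tY$.

These two components of $R$ determine the curvature of $N$ and the Jacobi operators on $N$ along geodesics of $\tY$. Hence $(\tY,N)$, with its Jacobi equations, is isomorphic to a totally geodesic hypersurface in the $n$-ball with its normal bundle.

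Let $\mathbb S$ be the space of holomorphic sections of $N$ which are Jacobi along all geodesics of $\tY$. Such a section is determined by its $1$-jet at a point, so $\dim_\RR\mathbb S\leq 2n$. It follows that $\mathbb S$ consists of the normal parts of the Killing fields of the $n$-ball. The automorphisms of $(\tY,N)$ act on $\mathbb S\simeq\CC^n$ through the standard representation of $\mathrm{SU}(n-1,1)$, or its dual, and through scalars of modulus one.

By the Borel density theorem, the real Zariski closure of the image of $\Gamma$ contains $\mathrm{SU}(n-1,1)$. As $n\geq3$, this group acts irreducibly over $\RR$ on $\mathbb S$. The subspace $\JJ\subset\mathbb S$ is non-zero and $\Gamma$-stable, so $\JJ=\mathbb S$ and $d=2n$.

\medskip
\noindent\emph{The case $n=2$.}
We have to exclude $d=3$. In that case, by \eqref{dichotomy}, the functions $\mu_{s,s'}$ span a $\Gamma$-stable complement of $\RR$ in $\cP$. There is only one such complement. It consists of the linear functions on the hyperboloid model of $\tY$, and these have no common zero. So $\JJ\to N_y$ is surjective for every $y$, and the $\JJ_y$ form a real line bundle on $Y$. By \eqref{inj} it embeds in $T^*Y\otimes N$. Therefore
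\begin{equation} \label{degrees}
\deg N=\deg TY.
\end{equation}

The fibres of $A\to X$ near $Y$ are curves. By \eqref{codazzi}, each $T_yY$ is thus a non-isolated critical point of the holomorphic sectional curvature $h$ on the sphere $\mathbb P(T_{\pi(y)}X)\simeq S^2\subset\RR^3$. The function $h$ is the restriction of a polynomial of degree at most two. Its critical points are the unit solutions $x$ of $Qx+b=tx$, $t\in\RR$, for some symmetric $Q$ and some vector $b$. There are infinitely many only if $Q$ has an eigenspace of dimension at least two orthogonal to $b$. Hence $h$ is invariant under the rotations about an axis, which we can choose not to pass through $T_yY$.

Since $h$ determines $R$, the axis gives a unitary basis in which the only non-zero components of $R$, up to symmetry, are
$$h_1=R_{1\bar11\bar1},\qquad h_2=R_{2\bar22\bar2},\qquad B=R_{1\bar12\bar2}<0.$$
Let $e$ span $T_yY$, with $|e|=1$, and let $u\in(0,1)$ be the squared modulus of its first coordinate. Then $h(e)=h_1u^2+4Bu(1-u)+h_2(1-u)^2$. As $e$ is critical,
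$$h(e)=h_1u+2B(1-u)=h_2(1-u)+2Bu.$$
Computing the Ricci curvature of $e$ in the two bases gives
$$h(e)+R(e,\bar e,\nu,\bar\nu)=h_1u+h_2(1-u)+B=2h(e)-B.$$
So $R(e,\bar e,\nu,\bar\nu)>h(e)$ at every point of $Y$. Integrating, $\deg N>\deg TY$, which contradicts \eqref{degrees}. \qed

\subsection{Proof of Theorem \ref{main}(b) when $d=2$}

We show that this case does not occur. Let $Y$ be any of the $Y_i$, and let $s,s'$ be a basis of $\JJ$. By \eqref{dichotomy} the function $\mu_{s,s'}$ is constant, and we may normalize it to $1$. Then $A\to X$ is a local diffeomorphism near $Y$. The ratio $\tau=s'/s$ maps $\tY$ to the upper half-plane, equivariantly for the linear holonomy $\Gamma\to\mathrm{SL}(\JJ)$, and $|s|^2=1/\Im\tau$.

The curvature of $N$ is therefore a fixed negative multiple of the pull-back by $\tau$ of the Poincar\'e metric. Since $N$ has negative curvature, $n=2$ and $\tau$ is a local biholomorphism. The pulled back metric descends to $Y$, so it is complete, and $\tau$ is a biholomorphism. In particular $\Gamma$ acts on $\JJ$ through a Fuchsian lattice, hence absolutely irreducibly.

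\medskip
Near $Y$, the manifold $A$ is locally the graph of a complex line field $L$ on $X$. Let $\varphi$ be a complete contraction of a product of $J$ and of covariant derivatives of $R$ and of the orthogonal projector onto $L$. We claim:
\begin{equation} \label{density}
\parbox{12cm}{If $\varphi$ vanishes on $Y_i$ for all large $i$, then it vanishes on a neighbourhood of $Y_i$ in $A$ for all large $i$.}
\end{equation}
By Proposition \ref{closure}(3), there are two analytic functions on $P$ which vanish on $A$ and whose Jacobian $\delta$ along the fibres of $\pi$ does not vanish identically on $A$. Implicit differentiation shows that on $A\cap\{\delta\neq0\}$ we have $\varphi=\psi/\delta^k$, with $\psi$ analytic on $P$. By Proposition \ref{closure}(2), the function $\delta\psi$ vanishes on $A$, while $\delta$ vanishes identically on only finitely many $Y_i$. Analytic continuation gives \eqref{density}.

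\medskip
We apply \eqref{density} twice. First, the Frobenius tensor of $L^\perp$ vanishes on the $Y_i$ by Proposition \ref{chart}(3). So $L^\perp$ is integrable near $Y=Y_i$ for large $i$. In the charts of Proposition \ref{chart} we then have $\xi_j=0$, the metric is $g_Y+q$, and the area form of $q$ does not depend on $y$. Each plaque has its own map $\tau_\lambda=s_2/s_1$ to the upper half-plane. The pull-back by $\tau_\lambda$ of the Poincar\'e metric of curvature $-1$ is a fixed multiple of $|\theta|\,g_Y$, where $\theta<0$ is the bisectional curvature of the pair $(L,L^\perp)$.

For $\sigma\in\JJ$, let $w_\sigma$ be the function on $\tY$ obtained by differentiating $\log|\theta|$ in the direction $\sigma$. Differentiating the condition that the pulled back metrics have curvature $-1$ gives $\Delta_0 w_\sigma=2w_\sigma$, where $\Delta_0$ is the Laplacian of the Poincar\'e metric of $\tY$. So the mean of $w_\sigma$ on the circle of centre $y$ and radius $r$ equals $w_\sigma(y)\cosh r$.

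On the other hand $|w_\sigma|\leq C|\sigma|$ by compactness of $Y$. On these circles $|\sigma|^2=|a\tau+b|^2/\Im\tau$ is $O(e^r)$, where $a,b$ are the real coordinates of $\sigma$. Hence $w_\sigma=0$, that is, $d\theta$ vanishes on $L^\perp$ at the points of $Y$. By \eqref{density} the same is true near $Y=Y_i$ for large $i$. We fix such a leaf.

\medskip
The maps $\tau_\lambda$ now all induce the same metric on $U$, so they differ by real M\"obius transformations. There is therefore a frame $e_1,e_2$ of $T\Lambda$, of area one, in which the coefficients of $q$ do not depend on $\lambda$. As $\tau$ is non-constant, this frame is unique up to a constant matrix in $\mathrm{SL}_2(\RR)$. The vector field
$$v=[e_1,e_2]=v_1e_1+v_2e_2$$
on the local leaf space is thus canonical, and is invariant under the holonomy of $Y$. Since $\Gamma$ acts absolutely irreducibly on $T_0\Lambda=\JJ$, we get $v(0)=0$, and the differential of $v$ at $0$ is scalar.

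Fix $y\in U$ and choose the frame orthonormal for $q_y$. The Gauss curvature of $q_y$ is $e_1v_2-e_2v_1-v_1^2-v_2^2$, which vanishes at $0$. But $F(\{y\}\times\Lambda)$ is tangent to $L^\perp$, so it is a complex curve in $X$. Its Gauss curvature is at most the holomorphic sectional curvature of $X$, which is negative. This contradiction completes the proof of Theorem \ref{main}(b). \qed

\subsection{Proof of Corollary \ref{cor1}}

Suppose that infinitely many closed totally geodesic hypersurfaces are not factors. Their volumes are bounded by Theorem \ref{main}(a). Their lifts are horizontal, so they have bounded degree in the projective variety $P$. Hence there is a smooth family $\mathcal Y\subset P\times B$ of subvarieties, over a smooth irreducible base of positive dimension, in which infinitely many of them appear as the fibres over a Zariski dense set of points $b_i$. The map $\mathcal Y\to X$ is dominant.

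The Kodaira--Spencer map at $b_i$ factors through the connecting map $H^0(\mathcal Y_{b_i},N)\to H^1(\mathcal Y_{b_i},T\mathcal Y_{b_i})$, which is zero by \eqref{split}. So the Kodaira--Spencer map vanishes generically, and the family becomes trivial on an \'etale cover of a dense open subset of $B$. Restricting to a general curve through a point above some $b_i$ shows that $\mathcal Y_{b_i}$ is a factor, a contradiction. \qed

\subsection{Proof of Corollary \ref{cor2}}

Suppose that $Y$ is a factor. Differentiating $Y\times T\to X$ along $T$ at a general point gives a finite map $Y\to X$ and a non-zero section of the pull-back of $TX$. This is impossible as $\Omega^1_X$ is ample.

So if $X$ has infinitely many closed totally geodesic hypersurfaces, Corollary \ref{cor1} provides a finite \'etale cover $S\times X'$ as in Theorem \ref{main}(a). This cover has ample cotangent bundle. As in Section \ref{dbig}, it follows that $X'$ is a point and that $S$ is a ball quotient. \qed

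\begin{rem}
Three points are left open. We do not know whether infinitely many totally geodesic factors of bounded volume force a finite cover of a K\"ahler--Einstein manifold to split off a curve. The analyticity of the metric in Theorem \ref{main}(b) is essential to our proof, as it is in Theorem \ref{FFL}. Finally, in higher codimension the Einstein equation determines only the curvature of $\det N$, so Step 1 of the proof of Theorem \ref{killing} does not apply.
\end{rem}

\begin{thebibliography}{BFMS23}

\bibitem[BFMS21]{BFMS1} U. Bader, D. Fisher, N. Miller, M. Stover, {\it Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. {\bf 193} (2021)

\bibitem[BFMS23]{BFMS2} U. Bader, D. Fisher, N. Miller, M. Stover, {\it Arithmeticity, superrigidity and totally geodesic submanifolds of $\mathrm{SU}(n,1)$}, Invent. Math. {\bf 233} (2023)

\bibitem[BU23]{BU} G. Baldi, E. Ullmo, {\it Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. {\bf 197} (2023)

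\bibitem[BO18]{BO} J. Berndt, C. Olmos, {\it On the index of symmetric spaces}, J. Reine Angew. Math. {\bf 737} (2018)

\bibitem[BH83]{BH} R. Blumenthal, J. Hebda, {\it De Rham decomposition theorems for foliated manifolds}, Ann. Inst. Fourier {\bf 33} (1983)

\bibitem[Bo79]{Bogomolov} F. Bogomolov, {\it Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. {\bf 13} (1979)

\bibitem[BDPP13]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. {\bf 22} (2013)

\bibitem[Ca53]{Calabi} E. Calabi, {\it Isometric imbedding of complex manifolds}, Ann. of Math. {\bf 58} (1953)

\bibitem[CP19]{CP} F. Campana, M. P\u aun, {\it Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IHES {\bf 129} (2019)

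\bibitem[CO08]{CO} S. Console, C. Olmos, {\it Level sets of scalar Weyl invariants and cohomogeneity}, Trans. Amer. Math. Soc. {\bf 360} (2008)

\bibitem[Da80]{Dani} S. G. Dani, {\it A simple proof of Borel's density theorem}, Math. Z. {\bf 174} (1980)

\bibitem[FFL24]{FFL} S. Filip, D. Fisher, B. Lowe, {\it Finiteness of totally geodesic hypersurfaces}, arXiv:2408.03430

\bibitem[Fra95]{Frankel} S. Frankel, {\it Locally symmetric and rigid factors for complex manifolds via harmonic maps}, Ann. of Math. {\bf 141} (1995)

\bibitem[Fri67]{Frisch} J. Frisch, {\it Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. {\bf 4} (1967)

\bibitem[Gra58]{Grauert} H. Grauert, {\it On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. {\bf 68} (1958)

\bibitem[Gro88]{Gromov} M. Gromov, {\it Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours {\bf 33}, Hermann (1988)

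\bibitem[Ha62]{Haefliger} A. Haefliger, {\it Vari\'et\'es feuillet\'ees}, Ann. Scuola Norm. Sup. Pisa {\bf 16} (1962)

\bibitem[Ma91]{Margulis} G. Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer (1991)

\bibitem[MM22]{MM} G. Margulis, A. Mohammadi, {\it Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems {\bf 42} (2022)

\bibitem[Mok89]{Mok} N. Mok, {\it Metric rigidity theorems on Hermitian locally symmetric manifolds}, World Scientific (1989)

\bibitem[Na90]{Nadel} A. Nadel, {\it Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle}, Ann. of Math. {\bf 132} (1990)

\bibitem[No60]{Nomizu} K. Nomizu, {\it On local and global existence of Killing vector fields}, Ann. of Math. {\bf 72} (1960)

\bibitem[Ull07]{Ullmo} E. Ullmo, {\it Equidistribution de sous-vari\'et\'es sp\'eciales II}, J. Reine Angew. Math. {\bf 606} (2007)

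\bibitem[Wh57]{Whitney} H. Whitney, {\it Elementary structure of real algebraic varieties}, Ann. of Math. {\bf 66} (1957)

\end{thebibliography}
\end{document}
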